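\documentclass[a4paper,11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Spaces of initial conditions]{Meromorphic solutions and spaces of initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34M55, 34M05; Secondary 32U05, 14E05.}
\keywords{Painlev\'e property; Okamoto space; Complete vector field; Plurisubharmonic variation}

\begin{abstract}
Consider an algebraic system of differential equations, of any order and in any number of independent variables, whose only
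movable singularities are poles. We prove that it has a space of initial conditions in the sense of Okamoto: it is
birationally equivalent to a regular system on a smooth quasi-projective variety where every solution can be continued
along every path. In particular, a rational vector field having a non-pluripolar set of solutions meromorphic on $\C$ is
birationally equivalent to a complete regular vector field on a smooth quasi-projective variety.
\end{abstract}

\maketitle

\section{Introduction}

In 1979, Okamoto \cite{Okamoto} gave a geometric meaning to the fact that the solutions of the six Painlev\'e equations
are meromorphic. By compactifying the phase space, blowing up, and removing a divisor, he obtained a family of algebraic surfaces
on which the equation is regular and from which no solution escapes. These {\it spaces of initial conditions}\, have become a
basic tool of the subject, see \cite{Sakai}, \cite{STT}, or the survey \cite{AGS}. Their existence, called the
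{\it geometric Painlev\'e property}\, in \cite{IIS} and \cite{InabaSaito}, clearly forces all movable singularities to be poles.
This paper settles the converse problem: {\it does every algebraic differential equation whose movable singularities are poles
have a space of initial conditions?}

Our setting is as follows. Let $B$ be a smooth irreducible complex affine variety of dimension $q \geq 1$. It is the space of
independent variables, with the fixed singularities removed. An {\it algebraic differential system}\, over $B$ consists of an irreducible
variety $M$, a dominant rational map $\pi : M \dashrightarrow B$, and an algebraic foliation $\fol$ of dimension~$q$ that is generically
transverse to the fibers of $\pi$. For $q=1$ this includes all equations $P(t,y,y',\ldots,y^{(k)})=0$ with $P$ an irreducible polynomial.
A {\it phase space}\, is a non-empty smooth affine Zariski-open set $U \subset M$ on which $\pi$ is a submersion and $\fol$ is regular and
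transverse to the fibers. The system has the {\it Painlev\'e property}\, if the solution through almost every point of $U$ can be continued
meromorphically along every path in $B$. This does not depend on $U$.

A {\it space of initial conditions}\, is a smooth quasi-projective variety $W$, with a smooth morphism $W \rightarrow B$, which is birational to $M$
over $B$ and has two properties. First, $\fol$ is regular and transverse to the fibers everywhere on $W$. Second, every path in $B$
lifts to the leaf through any point of $W$ lying over its origin.

\vspace{0.2cm}

\noindent {\bf Theorem A}. {\sl An algebraic differential system has a space of initial conditions if and only if it has the Painlev\'e property.
More precisely, assume that the Painlev\'e property holds and let $U$ be a phase space. Then:
\begin{itemize}
	\item There is a unique space of initial conditions $W$ which contains $U$ as a Zariski-open set and all of whose leaves meet $U$.

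	\item The points of $W$ are exactly the germs of meromorphic solutions of the system.
\end{itemize}}

\vspace{0.2cm}

Let us comment on the statement. Nothing is assumed about the order or the degree of the equations, and no Hamiltonian structure,
Lax pair, or first integral is required. Concretely, the theorem provides {\it finitely many birational changes of variables}\, such that
every pole of every solution becomes an ordinary Cauchy problem after one of them. This includes the special solutions at which
several poles of the general solution collide.

For autonomous equations, a much weaker assumption is enough. Recall that a vector field is {\it complete}\, if its solutions are holomorphic
on all of $\C$.

\vspace{0.2cm}

\noindent {\bf Theorem B}. {\sl Let $X$ be a rational vector field on a connected projective manifold $M$. The following are equivalent:
\begin{itemize}
	\item[(1)] The set of initial conditions whose solutions are meromorphic on $\C$ is not locally pluripolar.

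	\item[(2)] $X$ is birationally equivalent to a complete regular vector field on a smooth quasi-projective variety $W$.
\end{itemize}
Moreover, $W$ can be chosen to contain any given affine Zariski-open subset of $M$ on which $X$ is regular.}

\vspace{0.2cm}

\noindent {\bf Remark}. When the flow of $X$ comes from a birational action of an algebraic group, the existence of a regular model is
Weil's regularization theorem \cite{Weil}. In Theorem~B the flow is in general transcendental.

\vspace{0.1cm}

To the best of our knowledge, the earlier results in this direction concern either low dimensions or systems with additional structure.
First order equations are classical, see \cite{MvdP}, and vector fields with single-valued solutions on surfaces are described in
\cite{GR}. Spaces of initial conditions were built by explicit computation for the Painlev\'e equations \cite{Okamoto} and the
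Garnier systems \cite{Kimura}. They were built as moduli spaces of connections for isomonodromic systems \cite{IIS}, \cite{InabaSaito}. Adler and
van Moerbeke \cite{AvM} treated algebraically integrable systems. The program of completing a general phase space by means of
Laurent solutions is due to Ercolani and Siggia \cite{ES}. Coordinates regularizing a given {\it principal}\, family of Laurent solutions,
i.e., one with the maximal number of parameters, were constructed in \cite{HuYan} and \cite{Chiba} for systems subject to
quasi-homogeneity conditions.

Three difficulties separate these results from Theorem~A. One needs algebraic coordinates at the non-principal Laurent solutions.
One needs to know that finitely many charts are enough, although a priori even the orders of the poles might be unbounded. Finally, the
glued object must be quasi-projective.

\vspace{0.2cm}

\noindent {\bf Outline of the paper}.
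Our starting point is the method of Rebelo and Reis \cite{RR}, who studied the integrability of vector fields having a large
set of meromorphic solutions. They regard the poles as points to be added to the leaves, and show that, apart from a small set, each of these
points becomes regular after suitable blow ups. They then reach the exceptional leaves through a leafwise invariant that varies
plurisubharmonically, namely the Poincar\'e metric, by Brunella's theorem \cite{Brunella}.

We follow the same strategy with a different invariant. In Section~\ref{germs} all poles are added to the leaves at once. This gives a
complex manifold $W$, in the spirit of Palais \cite{Palais}, which has no obvious algebraic structure. In Section~\ref{coordinates} the
Poincar\'e metric is replaced by the {\it Nevanlinna characteristic of the solution}, which is plurisubharmonic as a function of the initial
condition and of the logarithm of the radius. For a fixed radius, it may grow too fast at infinity to carry algebraic information. However, its
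Legendre transform has logarithmic growth and still behaves well at any prescribed poles. This is a leafwise version of the attenuation of
singularities of Kiselman and Demailly \cite{Kiselman}, \cite{Demailly-reg}. The $L^2$-estimates then produce {\it rational}\, local
coordinates at every point of $W$.

Finiteness is proved in Section~\ref{finiteness}. The order of a pole is the residue of a logarithmic derivative. If it took infinitely many values,
it could be deformed infinitesimally, and this would force a logarithm into the variational equation. No reduction of singularities of
foliations is used. Theorems~A and~B are derived in Section~\ref{proofs}, and Section~\ref{comments} contains an application to the
Painlev\'e test.

\vspace{0.2cm}

\noindent {\bf Background material}. We write ``psh'' for ``plurisubharmonic''. Apart from textbook facts and Hironaka's resolution theorem,
the results used in the paper are the following.
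\begin{itemize}
	\item[(R)] {\it Rothstein's theorem}\, \cite{Rothstein}, in the form given by the cross theorem for meromorphic functions \cite{Kazaryan}, \cite{JP}.
	Let $D$ be a ball, let $G$ be a ball or $\C$, and let $G_0 \subset G$ be a ball. Let $f$ be holomorphic on $D \times G_0$ and let $A$
	be the set of $z \in D$ for which $f(z,\cdot)$ extends meromorphically to $G$. If $A$ has full measure, or if $G = \C$ and
	$A$ is not pluripolar, then $f$ extends meromorphically to $D \times G$.

	\item[(K)] {\it Kiselman's minimum principle}\, \cite{Kiselman}. Let $\Omega \subset \C^n \times \C$ be a pseudoconvex domain whose fibers over
	$\C^n$ are vertical strips or half-planes. If $v(w,\zeta)$ is psh on $\Omega$ and independent of $\im \zeta$, then $\inf_{\zeta} v(w,\zeta)$
	is psh or identically $-\infty$.

	\item[(H)] {\it The H\"ormander--Demailly estimate}\, \cite[Th\'eor\`eme~5.1]{Demailly-L2}. Let $\varphi$ be psh on a Stein manifold of
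	dimension~$n$ and let $g$ be a smooth $\bar\partial$-closed $(n,1)$-form. Assume that, on a neighborhood of the support of $g$, we have
	$i\partial\bar\partial \varphi \geq \omega$ for a K\"ahler form $\omega$, and that $\int |g|_{\omega}^2 e^{-\varphi} dV_{\omega} < \infty$.
	Then $g = \bar\partial \beta$ with $\int |\beta|^2 e^{-\varphi} < \infty$, where $|\beta|^2 = i^{n^2} \beta \wedge \bar\beta$.

	\item[(Q)] {\it The Chevalley--Kleiman criterion}, in Benoist's version \cite{Benoist}. A normal variety in which every finite set
	lies in an affine open set is quasi-projective.
\end{itemize}

\section{Differential systems, poles, and the space of germs}\label{germs}

Until the end of Section~\ref{finiteness}, we fix a system with the Painlev\'e property and a phase space $U$ of dimension~$n$. We embed
$B$ as a closed subvariety of an affine space. We also fix a closed embedding $x = (x_1, \ldots ,x_r) : U \rightarrow \C^r$ whose
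components include those of $\pi$. The fiber of $U$ over $b$ is denoted by $U_b$. A {\it ball}\, in a manifold is an open set biholomorphic
to a Euclidean ball.

\begin{defi}
A {\it solution}\, is a local holomorphic section of $\pi : U \rightarrow B$ tangent to $\fol$. A {\it meromorphic solution}\, on a connected
open set $G \subset B$ is a solution $s$, defined away from a proper analytic subset of $G$, such that the functions $x_j \circ s$ are
meromorphic on $G$. We denote by $W$ the set of germs of meromorphic solutions at the points of $B$.
\end{defi}

Since $U$ is closed in $\C^r$, it is identified with the set of germs $s$ for which $x \circ s$ is holomorphic. We set $H = W \setminus U$,
and the projection $W \rightarrow B$ is still called $\pi$.

Let $G \subset B$ be a ball, let $b_0 \in G$, and let $D$ be a small ball in $U_{b_0}$. The solutions $s_z$ through the points $z \in D$ form a
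flow box $D \times G_0$, where $G_0$ is a small ball around $b_0$. By Fubini's theorem and the monodromy theorem, almost every $s_z$ extends
meromorphically to $G$. Hence (R) shows that
\begin{equation}
(z,b) \longmapsto x (s_z (b)) \quad \text{is meromorphic on } D \times G . \label{joint}
\end{equation}
The polar set of this map contains no slice $\{ z\} \times G$, so that {\it every}\, $s_z$ is a meromorphic solution on $G$. As a meromorphic
solution is holomorphic at generic points, every germ in $\pi^{-1} (G) \subset W$ extends to $G$.

\begin{lemma}\label{localbiholo}
If $s_{z_1}$ is holomorphic at $b_1 \in G$, then $(z,b) \mapsto s_z (b)$ is a biholomorphism from a neighborhood of $(z_1,b_1)$
to an open subset of $U$.
\end{lemma}

\begin{proof}
Let $G' \subset G$ be the set of points $b$ such that $(z_1,b)$ is not in the polar set of~(\ref{joint}). It is open, dense, and connected.
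For $b \in G'$, the germ at $z_1$ of $z \mapsto s_z (b)$ is the holonomy of $\fol$ over a path in $G'$ from $b_0$ to $b$. It is therefore
invertible. Now choose $b \in G'$ close to $b_1$. The solutions $s_z$, for $z$ near $z_1$, then contain the plaques of a flow box around
$s_{z_1} (b_1)$, and $z$ is a transverse coordinate in this flow box.
\end{proof}

\begin{prop}\label{manifold}
The set $W$ is a Hausdorff, second countable, connected complex manifold containing $U$ as an open set. Furthermore:
\begin{itemize}
	\item[(1)] $\pi$ is a submersion on $W$, and $\fol$ extends to a regular foliation transverse to its fibers. Every leaf is a covering of $B$.

	\item[(2)] The map $x$ is meromorphic on $W$ and $H$ is its polar set. No open piece of a leaf is contained in $H$.
\end{itemize}
\end{prop}

\begin{proof}
With the above notation, let $\kappa : D \times G \rightarrow W$ send $(z,b)$ to the germ of $s_z$ at $b$. These maps are injective, and countably
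many of them cover $W$. Consider two of them, $\kappa$ and $\kappa'$, and a ball $G_1 \subset G \cap G'$ containing a point $b$.

If $\kappa (z,b) = \kappa' (z',b)$, we apply Lemma~\ref{localbiholo} at a point of $G_1$ where this solution is holomorphic. It gives a germ of
biholomorphism $h$ with $h(z) = z'$ and $s_y = s'_{h(y)}$ on $G_1$. Thus $\kappa = \kappa' \circ (h \times {\rm id})$ near $(z,b)$, and the maps $\kappa$ form a
foliated holomorphic atlas.

Next, assume that $\kappa (z,b)$ and $\kappa' (z',b)$ have no disjoint neighborhoods. Then there are $z_k \rightarrow z$ and $z_k' \rightarrow z'$
with $s_{z_k} = s'_{z'_k}$ on $G_1$. For generic $b_1 \in G_1$, the two maps~(\ref{joint}) are continuous at $(z,b_1)$ and $(z',b_1)$, respectively.
Hence $s_z = s'_{z'}$ on $G_1$, and $W$ is Hausdorff.

Each leaf is a covering of $B$ because germs extend to balls. Item~(2) follows from~(\ref{joint}) and Lemma~\ref{localbiholo}.
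In particular, $U$ is dense, so that $W$ is connected.
\end{proof}

It follows that every rational function on $U$ is meromorphic on $W$. For later use, we fix regular vector fields $\theta_1, \ldots ,\theta_l$ spanning
all tangent spaces of $B$. Their lifts tangent to $\fol$ are denoted by $X_1, \ldots ,X_l$. They are holomorphic on $W$ and algebraic on $U$.

\section{Characteristic functions and rational coordinates}\label{coordinates}

In this section we show that $W$ is locally algebraic.

\begin{defi}
An {\it algebraic chart}\, is a connected open set $V \subset W$ equipped with a structure of smooth quasi-affine variety, compatible with its
complex structure, such that $V$ and $U$ have a common non-empty open subvariety.
\end{defi}

\begin{prop}\label{charts}
Every finite set $S \subset W$ is contained in an algebraic chart.
\end{prop}

Proposition~\ref{charts} will be deduced from the following statement.

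\begin{prop}\label{rationalcoordinates}
Given a finite set $S \subset W$, there are rational functions $f_1, \ldots ,f_n$ on $U$ that are holomorphic local coordinates of $W$
at every point of $S$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{charts} assuming Proposition~\ref{rationalcoordinates}]
The field $\C (U)$ is a finite extension of $\C (f_1, \ldots ,f_n)$. Let $V_1$ be the normal affine variety whose coordinate ring is the integral
closure of $\C [f_1, \ldots ,f_n]$ in $\C (U)$. Near $w \in S$, the elements of this ring are meromorphic and integral over the holomorphic
functions, so they are holomorphic. We obtain a holomorphic germ $j : (W,w) \rightarrow V_1$, which is an embedding since the $f_i$ are coordinates.
A normal variety is locally analytically irreducible. Hence $V_1$ is smooth at $j(w)$ and $j$ is a local biholomorphism.

Let $V_2$ be the Zariski-open set of smooth points of $V_1$ at which $\pi$ and $X_1, \ldots ,X_l$ are regular. It contains $j(S)$, because a rational
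function that is holomorphic at a smooth point is regular there. On $V_2$, the map $\pi$ is a submersion and $\fol$ is regular and transverse to
the fibers. Let $V_0 \subset V_2$ be the largest open set on which the birational map to $U$ is an open immersion. The points whose germ of leaf is
contained in $V_2 \setminus V_0$ form a Zariski-closed set: it is defined by the equations of $V_2 \setminus V_0$ and their iterated derivatives under
the $X_i$. Let $V \subset V_2$ be its complement. The germ of leaf through $w \in S$ meets $U$, and $j$ sends the corresponding points to $V_0$.
Thus $j(S) \subset V$.

The leaf through a point of $V$ defines a germ of meromorphic solution, whence a map $\iota : V \rightarrow W$. In a flow box of $V$, we can use a
transversal contained in $V_0$, and then $\iota$ becomes one of the maps $\kappa$. So $\iota$ is a local biholomorphism. Being injective on the dense
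open set $V_0$, it is injective. Finally $\iota \circ j = {\rm id}$ by continuity, so that $\iota (V)$ is an algebraic chart containing $S$.
\end{proof}

In turn, Proposition~\ref{rationalcoordinates} rests on the existence of a suitable weight.

\begin{prop}\label{weight}
Given a finite set $S \subset W$, there is a psh function $\Psi$ on $U$ such that:
\begin{itemize}
	\item[(a)] $0 \leq \Psi \leq C \log (2 + |x|)$ for some constant $C$.

	\item[(b)] Near each point of $S$ we have $\Psi = \psi - \log |\tau|$. Here $\tau$ is a holomorphic function whose zero set is $H$, and $\psi$
	is bounded and strictly psh on a full neighborhood of the point in $W$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{rationalcoordinates} assuming Proposition~\ref{weight}]
Around the points of $S$, choose small disjoint coordinate balls on which (b) holds, with centered coordinates $z$, $|z|<1$.
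Let $0 \leq \chi \leq 1$ be a cut-off function supported in these balls and equal to~$1$ near $S$. For a large integer $m$, the function
$$
\varphi = 2m \Psi + (n+1) \chi \log |z|^2
$$
is psh on $U$ and satisfies $i \partial \bar\partial \varphi \geq i \partial \bar\partial |z|^2$ near the support of $\chi$.
Set $h_0 = 1$ and $h_k = z_k$ for $1 \leq k \leq n$. On $U$, consider the smooth $(n,0)$-forms
$$
\gamma_k = \chi \, h_k \, \tau^{-m} \, dz_1 \wedge \cdots \wedge dz_n \, .
$$
The form $\bar\partial \gamma_k$ vanishes near $S$, and $|\tau|^{-2m} e^{-2m\Psi} = e^{-2m\psi}$ is bounded. Hence (H) gives $\beta_k$ with
$\bar\partial \beta_k = \bar\partial \gamma_k$ and $\int_U |\beta_k|^2 e^{-\varphi} < \infty$. The form $\alpha_k = \gamma_k - \beta_k$ is holomorphic on $U$
and $\int_U |\alpha_k|^2 e^{-2m\Psi} < \infty$.

Take a smooth projective compactification of $U$ whose boundary is a divisor. By (a), the product of $\alpha_k$ with a high power of a local equation of
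the boundary is square integrable, so it extends holomorphically. Thus $\alpha_k$ is a rational form.

Near a point of $S$, the form $\tau^m \beta_k$ is holomorphic away from $H$ and square integrable against $|z|^{-2(n+1)}$. Therefore it extends across $H$ and
vanishes to order at least~$2$ at $z=0$. In other words,
$$
\tau^m \alpha_k = (h_k + O(|z|^2)) \, dz_1 \wedge \cdots \wedge dz_n \, .
$$
The functions $f_k = \alpha_k / \alpha_0$ have the required property.
\end{proof}

The rest of the section is devoted to Proposition~\ref{weight}. For $t \in \C^l$, let $\Phi (w,t)$ be the image of $w \in W$ under the time-one map of
$t \cdot X = \sum t_i X_i$. By Proposition~\ref{manifold}, it exists whenever the corresponding trajectory exists in $B$. The $\theta_i$ are
restrictions of polynomial vector fields. So, for a large constant $c$, the map $\Phi$ is defined for
$$
|t| < 2 e^{-\rho (w)} , \qquad \text{where} \quad \rho = c \log (2 + |\pi|^2) .
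$$
The function $\rho$ is positive, smooth, and psh on $W$. Similarly, the $X_i$ are restrictions to $U$ of polynomial vector fields, so there is $c' > c$ such that
\begin{equation}
\Phi (w,t) \in U \quad \text{and} \quad |x (\Phi (w,t)) - x(w)| \leq 1 \label{smalltime}
\end{equation}
whenever $w \in U$ and $|t| \leq (2 + |x(w)|^2)^{-c'}$.

Fix $w_0 \in W$ and a small coordinate ball $O$ around it. The map $\Phi$ is a submersion on $O \times \{ |t| < \frac{3}{2} e^{-\rho (w_0)} \}$. On this product of
balls, the polar divisor of $x \circ \Phi$ has an equation $\sigma_0$, whose zero set is $\Phi^{-1} (H)$. The map $\sigma = \sigma_0 \cdot (1, x \circ \Phi)$ is
holomorphic with values in $\C^{r+1}$. Denoting by $\mu$ the normalized Lebesgue measure on the unit ball of $\C^l$, we set
$$
v (w, \zeta) = \int \log |\sigma (w, e^{\zeta} t)| \, d\mu (t) \qquad \text{and} \qquad \tau (w) = \sigma_0 (w,0) \, .
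$$
The function $v$ is psh, independent of $\im \zeta$, and non-decreasing in $\re \zeta$. For $w \in U$, let
$$
T (w, \zeta) = v (w, \zeta) - \log |\tau (w)| \, .
$$
This is an averaged Nevanlinna--Cartan characteristic of the solution through $w$, at radius $|e^{\zeta}|$. By the mean value property, it does not change when
$\sigma_0$ is multiplied by a unit. Hence $T$ is a well-defined psh function on $\{ (w,\zeta) \in U \times \C : \re \zeta < -\rho (w) \}$. The sub-mean value
inequality gives $T \geq 0$.

\begin{lemma}\label{lowerbound}
There are constants $N, C \geq 0$ such that $v (w, \zeta) \geq N \re \zeta - C$ for $w$ near $w_0$ and $\re \zeta < -\rho (w)$.
\end{lemma}

\begin{proof}
Near $t=0$, the map $\Phi (w_0, \cdot)$ is a submersion to the leaf through $w_0$. Thus $\sigma_0 (w_0, \cdot)$ is not identically zero. After a unitary change of $t = (t_1,t')$,
the Weierstrass preparation theorem gives
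$$
|\sigma (w,t)| \geq |\sigma_0 (w,t)| \geq \epsilon \prod_{k=1}^N |t_1 - a_k (w,t')|
$$
for some $\epsilon > 0$ and all $(w,t)$ near $(w_0,0)$. The mean of $\log |t_1 - a|$ over the circle $|t_1| = R$ is at least $\log R$, whatever $a$ is.
This proves the estimate when $\re \zeta$ is below a fixed constant. The remaining values of $\zeta$ are covered by monotonicity.
\end{proof}

\begin{lemma}\label{strict}
The function $v$ is strictly psh near every point $(w, \zeta)$ of its domain.
\end{lemma}

\begin{proof}
Set $g_t (w, \zeta) = \Phi (w, e^{\zeta} t)$ and fix $(w,\zeta)$. For $t$ in a dense open subset $E$ of the unit ball, $g_t (w,\zeta)$ lies in $U$. The integrand defining $v$ is then smooth
near $(w,\zeta)$, and its Levi form is the pull-back by $g_t$ of the Fubini--Study form of $U \subset \C^r$.

Consider a vector killed by $dg_t$ for all $t \in E$. By continuity, it is killed by $dg_t$ for all $t$. Taking $t=0$, we see that it is a multiple of
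$\partial /\partial \zeta$. Now $\partial g_t / \partial \zeta$ is the value of $e^{\zeta} \, t \cdot X$ at $g_t (w,\zeta)$, and it is non-zero as soon as
$t \cdot X$ does not vanish at $w$. So the vector is zero. Consequently, there are finitely many points of $E$ whose Levi forms have a positive definite sum.
The integral over small neighborhoods of these points is smooth and strictly psh near $(w,\zeta)$. The rest of the integral is psh.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weight}]
Choose $\lambda$ larger than the numbers $N$ attached by Lemma~\ref{lowerbound} to the points of $S$, and define
$$
\Psi (w) = \inf_{\re \zeta < -\rho (w)} \big( T (w, \zeta) - \lambda \re \zeta \big) , \qquad w \in U .
$$
This function is non-negative. Since $\rho$ is psh, (K) applies over coordinate balls and shows that $\Psi$ is psh.

To bound $\Psi (w)$, take $\zeta = -c' \log (2 + |x(w)|^2)$. By~(\ref{smalltime}), the function $\sigma_0 (w, \cdot)$ has no zeros on the ball of radius $e^{\zeta}$.
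Hence $T (w, \zeta)$ is the mean of $\log |(1, x \circ \Phi)|$ over this ball, and so it is at most $\log (2 + |x(w)|)$. This proves~(a).

Near $w_0 \in S$ we have $\Psi = \psi - \log |\tau|$, where
$$
\psi (w) = \inf_{\re \zeta < -\rho (w)} \big( v (w, \zeta) - \lambda \re \zeta \big) .
$$
The choice $\zeta = -\rho (w) - 1$ shows that $\psi$ is bounded above near $w_0$. On the other hand, Lemma~\ref{lowerbound} gives
$v - \lambda \re \zeta \geq (\lambda - N) |\re \zeta| - C$. Therefore $\psi$ is bounded. Moreover, for a large constant $c_1$, the infimum
does not change if it is taken over $-c_1 < \re \zeta < -\rho (w)$.

We now apply Lemma~\ref{strict} along the compact segment $\{ w_0 \} \times [-c_1, -\rho (w_0)]$, recalling that $v$ does not depend on $\im \zeta$. After
shrinking $O$, we find $\epsilon > 0$ such that $v - \epsilon |w|^2$ is psh on $\{ w \in O, \; -c_1 < \re \zeta < -\rho (w) \}$. By (K), the function $\psi - \epsilon |w|^2$ is
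psh. This proves~(b), and with it Propositions~\ref{rationalcoordinates} and~\ref{charts}.
\end{proof}

\section{Laurent solutions, orders of poles, and finiteness}\label{finiteness}

The aim of this section is the following theorem.

\begin{theorem}\label{finitecover}
The manifold $W$ is covered by finitely many algebraic charts.
\end{theorem}

The main step will be applied to both $W$ and its tangent bundle, so we isolate the relevant assumptions. A triple $(W,U,X)$ is called {\it admissible}\, if:
\begin{itemize}
	\item $U$ is a smooth affine variety and is the complement of a nowhere dense analytic subset $H$ of the complex manifold $W$.

	\item The regular functions on $U$ are meromorphic on $W$.

	\item $X$ is a holomorphic vector field on $W$ which is algebraic on $U$.
\end{itemize}
The local flow of $X$ is denoted by $\phi_t$. Note that the generator of the tangent flow $D\phi_t$ makes $(TW, TU)$ into another admissible triple.

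An {\it arc}\, is a germ at $t=0$ of an integral curve $\gamma (t) = \phi_t (w)$ not contained in $H$. For $f \in \C [U]$, the function $f \circ \gamma$ is
a Laurent series in $t$. A {\it variation}\, of $\gamma$ is a vector field along $\gamma$ of the form $J(t) = D\phi_t (J_0)$, with $J_0 \in T_w W$. The function $df (J)$ is
then a Laurent series as well, and
\begin{equation}
\frac{d}{dt} \, df (J) = d (Xf) (J) \, . \label{variation}
\end{equation}

\begin{prop}\label{boundedorders}
Let $(W,U,X)$ be admissible and let $f \in \C [U]$. As $\gamma$ ranges over the arcs with $f \circ \gamma \neq 0$, the integer $\ord (f \circ \gamma)$ takes only finitely many values.
\end{prop}

We need some preparation. A sequence of arcs $\gamma_i$ is {\it generic}\, in a closed subvariety $Y \subset U$ if all the punctured arcs lie in $Y$,
while each proper closed subset of $Y$ contains them for only finitely many~$i$. Every sequence has a subsequence that is generic in some irreducible $Y$:
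take $Y$ minimal among the closed sets containing infinitely many terms. This $Y$ is invariant by $X$. The same terminology will be used for sequences of points.

Let $(\gamma_i)$ be generic in $Y$ and let $u \in \C [U]$. Let $m \geq 0$ be the smallest integer such that $u, Xu, \ldots ,X^m u$ are algebraically dependent on $Y$, and
let $P$ be a relation of minimal degree among them. Denote by $P_0, \ldots ,P_m$ the partial derivatives of $P$, evaluated at $(u, \ldots ,X^m u)$. Then $P_m$ is not identically zero on $Y$.
Setting $b_j = P_j / P_m \in \C (Y)$, we have on $Y$
\begin{equation}
d (X^m u) + \sum_{j<m} b_j \, d(X^j u) = 0 \, . \label{relation}
\end{equation}

\begin{lemma}\label{fuchs}
For all but finitely many $i$, every solution of the linear equation
\begin{equation}
\eta^{(m)} + \sum_{j<m} (b_j \circ \gamma_i) \, \eta^{(j)} = 0 \label{linear}
\end{equation}
has the form $du (J)$, with $J$ a variation of $\gamma_i$. Moreover $\ord (b_j \circ \gamma_i) \geq j-m$, and the roots of the monic indicial polynomial $p_i$
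of~(\ref{linear}) are exactly the orders of its non-zero solutions.
\end{lemma}

\begin{proof}
For all but finitely many $i$, the punctured arc lies in the open part of $Y$ where $Y$ is smooth, $P_m \neq 0$, and $du, \ldots ,d(X^{m-1} u)$ are independent.
Fix a small $t_0 \neq 0$. Every vector tangent to $Y$ at $\gamma_i (t_0)$ is the value of a variation $J$, which stays tangent to $Y$ because $Y$ is invariant.
By~(\ref{variation}) and~(\ref{relation}), the function $du(J)$ solves~(\ref{linear}), and its Cauchy data at $t_0$ are arbitrary. This proves the first assertion.

In particular, all solutions are meromorphic at $t=0$, and Fuchs' criterion gives the bound on the coefficients. The order of a non-zero solution is a root of $p_i$.
Since an $m$-dimensional space of Laurent series exhibits exactly $m$ different orders, there are no other roots.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{boundedorders}]
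Assume that there are arcs $\gamma_i$ for which the integers $N_i = \ord (f \circ \gamma_i)$ are pairwise distinct. Replacing $U$ by $\{ f \neq 0\}$, we can suppose that
$u = Xf / f$ is regular. Then
$$
u \circ \gamma_i = \frac{N_i}{t} + \text{holomorphic terms} .
$$
We pass to a subsequence generic in some $Y$ and use the preceding notation. For every variation $J$, the series $du (J)$ is the derivative of the
Laurent series $df (J) / f$. It has no residue, so its order is not $-1$. Lemma~\ref{fuchs} yields
\begin{equation}
p_i (-1) \neq 0 \quad \text{for all but finitely many } i . \label{notaroot}
\end{equation}

We will contradict this by differentiating with respect to $N_i$. Fix a non-principal ultrafilter on $\N$, and say that a property holds for {\it most}\, $i$ if it holds on a
member of the ultrafilter. Let $k \supset \C$ be the corresponding ultrapower of $\C$, i.e., the field of complex sequences modulo equality for most~$i$. Let
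$\mathcal{O}$ consist of those $g \in \C (Y)$ for which there is a constant $c$ with $\ord (g \circ \gamma_i) \geq -c$ for most~$i$. This is a ring containing $g$ or $1/g$ for each $g \neq 0$,
so it is a valuation ring of $\C (Y)$. Taking classes in $k$ coefficient by coefficient, we get a homomorphism of $\C$-algebras
$$
\mathcal{O} \longrightarrow k((t)) , \qquad g \longmapsto \bar{g} ,
$$
which transforms $X$ into $d/dt$. The functions $X^j u$ belong to $\mathcal{O}$, and so do the $b_j$ by Lemma~\ref{fuchs}.

The class $N \in k$ of the sequence $(N_i)$ does not lie in $\C$, so it is transcendental over $\C$. Hence there is a $\C$-derivation $\delta$ of $k$ with $\delta N = 1$.
Let $\delta$ act on the coefficients of the elements of $k((t))$. It commutes with $d/dt$, and
$$
\eta = \delta \bar{u} = t^{-1} + \text{terms of non-negative order} .
$$

\vspace{0.1cm}

\noindent {\it Claim}. We have $\eta^{(m)} + \sum_{j<m} \bar{b}_j \, \eta^{(j)} = 0$.

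\vspace{0.1cm}

\noindent {\it Proof of the Claim}. Choose a smooth projective model of $Y$ on which $u, \ldots ,X^m u$ and the $b_j$ define morphisms to the projective line.
Let $A \subset \mathcal{O}$ be the local ring of the center of $\mathcal{O}$ on this model. Each of these functions lies in $A$. Indeed, otherwise its inverse would lie in the maximal
ideal of $A$, and thus in that of $\mathcal{O}$. By smoothness, the module of differentials $\Omega_{A/\C}$ is free, so it injects into $\Omega_{\C(Y)/\C}$.
Therefore~(\ref{relation}) holds in $\Omega_{A/\C}$. It only remains to evaluate this relation on the $\C$-derivation $A \rightarrow k((t))$ given by $g \mapsto \delta \bar{g}$.\qed

\vspace{0.1cm}

Since $\ord \bar{b}_j \geq j-m$, the coefficient of $t^{-1-m}$ in the identity of the Claim is the class of the sequence $(p_i (-1))$. Thus $p_i (-1) = 0$ for most~$i$, which
contradicts~(\ref{notaroot}).
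\end{proof}

We return to the manifold $W$ of Section~\ref{germs}. For every linear combination $X$ of $X_1, \ldots ,X_l$, the triple $(W,U,X)$ is admissible. The next lemma
combines Proposition~\ref{boundedorders} with a recursion going back to Hurwitz \cite{Hurwitz}.

\begin{lemma}\label{family}
Let $(\gamma_i)$ be a sequence of arcs of $X$. After passing to a subsequence, there are an irreducible affine variety $Z$, a sequence of points $z_i$ generic in $Z$,
and a vector of formal Laurent series $\xi \in \C [Z] ((t))^r$ such that $\xi (z_i, t) = x (\gamma_i (t))$ for all $i$.
\end{lemma}

\begin{proof}
We can assume that $(\gamma_i)$ is generic in some $Y$. Let $u$ be one of the coordinates $x_1, \ldots ,x_r$, with $m$, $P$, and $p_i$ as above.
We apply Proposition~\ref{boundedorders} to the functions $u$ and $P_m$ on $U$, and to the function $du$ on $TU$. In view of Lemma~\ref{fuchs}, we can pass to a
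subsequence along which:
\begin{itemize}
	\item $\ord (u \circ \gamma_i) \geq -c$ for a constant $c$;

	\item $P_m \circ \gamma_i = a_i t^e + \cdots$, with $a_i \neq 0$ and $e$ independent of $i$;

	\item the polynomial $p_i = p$ does not depend on $i$.
\end{itemize}
Write $u \circ \gamma_i = \sum_k u_{i,k} t^k$. Given $k$, split this series as $y + \epsilon$, where $y$ consists of the terms of degree less than~$k$.
Since $P$ vanishes along $\gamma_i$, Taylor's formula gives
$$
P (y, y', \ldots ,y^{(m)}) = - \sum_{j \leq m} (P_j \circ \gamma_i) \, \epsilon^{(j)} + O (t^{2k - c_2}) ,
$$
with $c_2$ independent of $i$ and of $k \geq m$. By Lemma~\ref{fuchs}, the sum equals $a_i \, p(k) \, u_{i,k} \, t^{k+e-m}$ plus terms of higher order. Hence there is $k_0$, independent of~$i$, such that
for $k \geq k_0$ we have $p(k) \neq 0$ and
$$
u_{i,k} = - \frac{1}{a_i \, p(k)} \cdot \big( \text{coefficient of } t^{k+e-m} \text{ in } P (y, y', \ldots ,y^{(m)}) \big) .
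$$
For $k_0$ large, $a_i$ is a fixed polynomial $a$ in the coefficients $u_{i,k}$ with $-c \leq k < k_0$. By induction, each coefficient of $u \circ \gamma_i$ is a polynomial, independent of $i$,
in these initial coefficients and in $1/a$.

We do this for each of the $r$ coordinates. Let $z_i$ be the list of all initial coefficients. It is a point of the affine variety where none of the $r$ polynomials $a$
vanishes. To conclude, we pass to a subsequence that is generic in a closed irreducible subvariety $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finitecover}]
By Proposition~\ref{charts} and second countability, $W$ is covered by a sequence $V_1, V_2, \ldots$ of affine algebraic charts. Assume for a contradiction that there are points
$w_i \notin V_1 \cup \cdots \cup V_i$ for all~$i$. The germ of leaf through $w_i$ is not contained in $H$. Hence, for almost every linear combination $X$ of $X_1, \ldots ,X_l$,
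all the curves $\gamma_i (t) = \phi_t (w_i)$ are arcs. We fix such an $X$ and apply Lemma~\ref{family}. Since the $z_i$ are Zariski-dense in $Z$, the series $\xi$
satisfies the equations of $U \subset \C^r$ and the differential equation defined by $X$.

Pick a term of the resulting subsequence and denote the corresponding data by $w$, $\gamma$, and $z$. Let $V$ be one of the charts $V_k$ containing $w$. We will prove that $V$ contains infinitely
many $w_i$, which is the desired contradiction.

The rational map $x$ is regular on $V$ at the points $\gamma (t)$, $t \neq 0$. We can therefore write $x = F/Q$, with $F \in \C [V]^r$, $Q \in \C [V]$, and $Q \circ \gamma \neq 0$.
If $g \in \C [V]$ and $v$ is a point of $V$ with values in a $\C$-algebra, we set $g (\phi_t v) = \sum_k (X^k g)(v) \, t^k / k!$. Let $R$ be the completed local ring of $Z$ at $z$,
with maximal ideal $\mm$.

\vspace{0.1cm}

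\noindent {\it Claim}. There is a point $v \in V(R)$, reducing to $w$ modulo $\mm$, such that
\begin{equation}
Q (\phi_t v) \, \xi = F (\phi_t v) \, . \label{incidence}
\end{equation}

\vspace{0.1cm}

\noindent {\it Proof of the Claim}. Modulo $\mm$, the point $w$ is a solution. Suppose that we have a solution modulo $\mm^j$, $j \geq 1$. As $V$ is smooth, it lifts to a point $v$ with values in $R/\mm^{j+1}$.
The series $Q (\phi_t v)$ is invertible in $(R/\mm^{j+1})((t))$, and $\xi_v = F (\phi_t v) / Q (\phi_t v)$ satisfies the same algebraic and differential equations as $\xi$. The difference
$\xi - \xi_v$ has coefficients in $\mm^j / \mm^{j+1}$. Thus it belongs to $\mathcal{J} \otimes \mm^j / \mm^{j+1}$, where $\mathcal{J}$ is the space of formal Laurent solutions, tangent to $U$,
of the variational equation along $\gamma$.

This equation has rank $n$, so that $\dim_{\C} \mathcal{J} \leq n$. Hence the injective map $T_w V \rightarrow \mathcal{J}$ given by $J_0 \mapsto dx (D\phi_t (J_0))$ is bijective.
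Changing the lift $v$ by an element of $T_w V \otimes \mm^j / \mm^{j+1}$ changes $\xi_v$ by the image of this element. We can therefore arrange that $\xi_v = \xi$ modulo $\mm^{j+1}$.
The Claim follows by passing to the limit.\qed

\vspace{0.1cm}

Choose $k$ with $(X^k Q)(w) \neq 0$. The coefficients of~(\ref{incidence}) are polynomial equations on $V \times Z$. They define a closed subscheme $I$ of the affine variety
$\{ X^k Q \neq 0 \} \times Z$. By the Claim, the injection $\C [Z] \rightarrow R$ factors through the coordinate ring of $I$. Thus $I \rightarrow Z$ is dominant, and its image contains
a dense Zariski-open set. In particular, it contains all but finitely many $z_i$.

For such an index $i$, there is $v_i \in V$ with $Q (\phi_t v_i) \neq 0$ and $x (\phi_t v_i) = x (\gamma_i (t))$ as Laurent series. For small $t \neq 0$, both $\phi_t (v_i)$ and $\gamma_i (t)$ lie in $U$, so they are equal.
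Letting $t \rightarrow 0$, we obtain $w_i = v_i \in V$. The theorem is proved.
\end{proof}

\section{Proofs of Theorems~A and~B}\label{proofs}

We first record a rigidity property that accounts for the uniqueness in Theorem~A.

\begin{lemma}\label{uniqueness}
Let $W$ and $W'$ be spaces of initial conditions of the same system. The largest Zariski-open subsets of $W$ and $W'$ identified by the natural birational map
$f : W \dashrightarrow W'$ are unions of leaves.
\end{lemma}

\begin{proof}
Over a ball $G \subset B$, path lifting identifies $W$ and $W'$ with products $E \times G$ and $E' \times G$ carrying the horizontal foliations. Assume that $f$ is a local isomorphism
at $(z,b)$. Near this point, $f = h \times {\rm id}$, where $h$ is a biholomorphism defined on a ball $D \subset E$. By analytic continuation, the same formula holds on $D \times G$.
So $f$ is a local biholomorphism, and hence a local isomorphism, at every point of $\{ z\} \times G$. The same applies to $f^{-1}$.
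\end{proof}

\begin{proof}[Proof of Theorem~A]
Assume that a space of initial conditions exists. Almost every point of $U$ lies in an open subvariety common to this space and $U$. The solution through such a point continues
holomorphically in the space of initial conditions along every path. The rational functions $x_j$ are meromorphic along it, so the Painlev\'e property holds.

Conversely, assume the Painlev\'e property and let $W$ be the manifold of Proposition~\ref{manifold}. Let $V$ and $V'$ be algebraic charts. They have a common open subvariety $O$, which is dense in $W$.
As $W$ is Hausdorff, the diagonal of $V \cap V'$ is the closure in $V \times V'$ of the diagonal of $O$. It is therefore a closed algebraic subvariety. Its projections to $V$ and $V'$
are injective local biholomorphisms, so they are open immersions. Thus the algebraic charts glue to a smooth separated scheme whose associated complex manifold is $W$, and $U$ is an open subscheme.

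By Theorem~\ref{finitecover}, this scheme is a variety. By Proposition~\ref{charts}, every finite subset of $W$ lies in a quasi-affine open set, and hence in an affine one.
So $W$ is quasi-projective by~(Q). The map $\pi$ and the vector fields $X_i$ are rational and holomorphic on $W$, so they are regular. Proposition~\ref{manifold} now says that $W$ is a space
of initial conditions all of whose leaves meet $U$. Uniqueness follows from Lemma~\ref{uniqueness}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Clearly (2) implies (1). Assume (1) and let $U \subset M$ be a non-empty affine Zariski-open set on which $X$ is regular. Let $A \subset U$ be the set of points whose solutions are meromorphic on $\C$.
If $D$ is a relatively compact ball in $U$ and $A \cap D$ is not pluripolar, then (R), applied to the coordinates of the local flow, shows that $D \subset A$. There is at least one such ball, and $U$ is connected.
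Hence $A = U$.

It follows that the system defined by $X + \partial /\partial t$ on $U \times \C \rightarrow \C$ has the Painlev\'e property. Let $W$ be the fiber over $t=0$ of the space given by Theorem~A. This space is
biholomorphic to $W \times \C$. So $W$ is a connected smooth quasi-projective variety containing $U$ as a Zariski-open set, and its points are the solutions of $X$ on $U$, meromorphic on $\C$.

For $a \in \C$, consider the map $U \rightarrow W$ sending $p$ to the solution that takes the value $p$ at time $a$. By the construction of Section~\ref{germs}, these maps form a holomorphic atlas of $W$.
The group $\C$ acts on $W$ by translation of time, and it permutes these charts. In each of them, the action is locally given by the flow of $X$. The action is therefore holomorphic,
and its generator is a complete holomorphic vector field extending $X$. Being rational, this vector field is regular.
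\end{proof}

\section{Final comments and the Painlev\'e test}\label{comments}

The assumption of Theorem~A cannot be weakened in the manner of Theorem~B. Let $B = \C \setminus \{ 0,1\}$ and consider the second order equation satisfied by $y = \sqrt{\psi}$, where $\psi$ solves Legendre's equation
$$
\big( t(t-1) \psi' \big)' + \tfrac{1}{4} \psi = 0 \, .
$$
On the universal covering of $B$ there is a basis of solutions $\omega_1, \omega_2$ such that $\omega_1$ has no zeros and $\omega_2 / \omega_1$ is a biholomorphism onto the upper half-plane.
Write $\psi = a (\omega_2 - c \, \omega_1)$ with $a \neq 0$. For $\im c < 0$, the solution $y$ is holomorphic on the whole universal covering. For $\im c > 0$, it has a movable branch point. Thus an open set of
meromorphic solutions does not suffice over a hyperbolic base.

We close with a consequence for the Painlev\'e test. In practice, one looks for finitely many families of Laurent solutions, with the lower families arising as degenerations of principal ones,
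see \cite{ES} and \cite{AvM}. This picture is in fact a necessary condition for the Painlev\'e property.

\begin{prop}
Consider a system of order $n-1$ with the Painlev\'e property over a Zariski-open set $B \subset \C$, and fix a phase space $U$. The germs of meromorphic solutions having a pole are divided into finitely
many irreducible algebraic families. On each family, the orders of the poles are constant and the Laurent coefficients are regular functions. Every family lies in the closure of a family
depending on $n-1$ parameters.
\end{prop}

\begin{proof}
These germs are the points of $H = W \setminus U$. This set is algebraic by Theorem~A. Being a polar set, it is empty or of pure dimension $n-1$. Let $Z \subset H$ be an irreducible subvariety.
On an affine chart meeting $Z$, write $x = F/Q$, where $Q$ does not vanish identically on the germ of leaf through some point of $Z$. The Taylor coefficients of $F$ and $Q$ along the leaves are regular
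functions. On a dense Zariski-open subset of $Z$, the orders of these series are constant, and so the Laurent coefficients of $F/Q$ are regular. Noetherian induction gives a finite partition of $H$
into such sets, and those of dimension $n-1$ have dense union.
\end{proof}

The proof of Proposition~\ref{boundedorders} is by contradiction. It gives no bound on the number of these families, nor on the orders of their poles.

\begin{thebibliography}{99}

\bibitem{AvM} M. Adler and P. van Moerbeke, The complex geometry of the Kowalewski--Painlev\'e analysis, {\it Invent. Math.} {\bf 97} (1989).

\bibitem{AGS} G. Alecci, M. Graffeo, and A. Stokes, Classical algebraic geometry and discrete integrable systems, arXiv:2510.12647.

\bibitem{Benoist} O. Benoist, Quasi-projectivity of normal varieties, {\it Int. Math. Res. Not.} (2013), no.~17.

\bibitem{Brunella} M. Brunella, Uniformisation of foliations by curves, in {\it Holomorphic dynamical systems}, Lecture Notes in Math. {\bf 1998}, Springer, 2010.

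\bibitem{Chiba} H. Chiba, Kovalevskaya exponents and the space of initial conditions of a quasi-homogeneous vector field, {\it J. Differential Equations} {\bf 259} (2015).

\bibitem{Demailly-L2} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete,
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 15} (1982).

\bibitem{Demailly-reg} J.-P. Demailly, Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection, in {\it Contributions to complex analysis and analytic geometry}, Vieweg, 1994.

\bibitem{ES} N. Ercolani and E. Siggia, Painlev\'e property and geometry, {\it Physica D} {\bf 34} (1989).

\bibitem{GR} A. Guillot and J. Rebelo, Semicomplete meromorphic vector fields on complex surfaces, {\it J. Reine Angew. Math.} {\bf 667} (2012).

\bibitem{HuYan} J. Hu and M. Yan, Painlev\'e test and the resolution of singularities for integrable equations, preprint, 2013.

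\bibitem{Hurwitz} A. Hurwitz, Sur le d\'eveloppement des fonctions satisfaisant \`a une \'equation diff\'erentielle alg\'ebrique, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 6} (1889).

\bibitem{IIS} M. Inaba, K. Iwasaki, and M.-H. Saito, Moduli of stable parabolic connections, Riemann--Hilbert correspondence and geometry of Painlev\'e equation of type VI, Part I,
{\it Publ. Res. Inst. Math. Sci.} {\bf 42} (2006).

\bibitem{InabaSaito} M. Inaba and M.-H. Saito, Moduli of unramified irregular singular parabolic connections on a smooth projective curve, {\it Kyoto J. Math.} {\bf 53} (2013).

\bibitem{JP} M. Jarnicki and P. Pflug, An extension theorem for separately meromorphic functions with pluripolar singularities, {\it Kyushu J. Math.} {\bf 57} (2003).

\bibitem{Kazaryan} M. V. Kazaryan, Meromorphic continuation with respect to groups of variables, {\it Mat. Sb.} {\bf 125} (1984).

\bibitem{Kimura} H. Kimura, Uniform foliation associated with the Hamiltonian system $\mathcal{H}_n$, {\it Ann. Scuola Norm. Sup. Pisa} {\bf 20} (1993).

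\bibitem{Kiselman} C. O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, {\it Invent. Math.} {\bf 49} (1978).

\bibitem{MvdP} G. Muntingh and M. van der Put, Order one equations with the Painlev\'e property, {\it Indag. Math.} {\bf 18} (2007).

\bibitem{Okamoto} K. Okamoto, Sur les feuilletages associ\'es aux \'equations du second ordre \`a points critiques fixes de P. Painlev\'e, {\it Japan. J. Math.} {\bf 5} (1979).

\bibitem{Palais} R. Palais, A global formulation of the Lie theory of transformation groups, {\it Mem. Amer. Math. Soc.} {\bf 22} (1957).

\bibitem{RR} J. C. Rebelo and H. Reis, Integrability of vector fields and meromorphic solutions, arXiv:2205.08626.

\bibitem{Rothstein} W. Rothstein, Ein neuer Beweis des Hartogsschen Hauptsatzes und seine Ausdehnung auf meromorphe Funktionen, {\it Math. Z.} {\bf 53} (1950).

\bibitem{STT} M.-H. Saito, T. Takebe, and H. Terajima, Deformation of Okamoto--Painlev\'e pairs and Painlev\'e equations, {\it J. Algebraic Geom.} {\bf 11} (2002).

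\bibitem{Sakai} H. Sakai, Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations, {\it Comm. Math. Phys.} {\bf 220} (2001).

\bibitem{Weil} A. Weil, On algebraic groups of transformations, {\it Amer. J. Math.} {\bf 77} (1955).

\end{thebibliography}

\end{document}
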